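\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Ricci-Flat Limit Spaces of Non-Integer Hausdorff Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ricci-flat metrics, collapsing, Hausdorff dimension}

\begin{abstract}
Cheeger and Colding asked whether a limit of manifolds with Ricci curvature bounded below has integer Hausdorff dimension. Pan and Wei showed that it need not, using metrics of positive Ricci curvature. We show that the answer remains negative for Einstein metrics. In every dimension $n\geq12$ there is a complete Ricci-flat manifold whose asymptotic cone has rectifiable dimension $3$ and Hausdorff dimension strictly between $3$ and $4$. The metric is obtained by gluing one periodic Weyl metric along an axis of another.
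\end{abstract}

\maketitle

\section{Introduction}

\subsection{The dimension of a Ricci limit space}
A sequence of complete pointed $n$-manifolds with a common lower bound on the Ricci curvature has a Gromov--Hausdorff convergent subsequence. If the volume of unit balls does not tend to zero, the limit has Hausdorff dimension $n$ \cite{CC}. In the collapsing case, Colding and Naber \cite{CN} proved that there is an integer $k$ such that the tangent cone is $\R^k$ at almost every point for the limit measure. This integer is called the \emph{rectifiable dimension}.

Cheeger and Colding \cite{CC} asked whether the Hausdorff dimension of a collapsed limit is also an integer. A related question is whether it equals $k$; see \cite{Naber}. Pan and Wei \cite{PW} gave counterexamples to both statements. Their spaces are asymptotic cones of warped products with positive Ricci curvature, and were identified in \cite{DHPW} as Grushin half-planes. The construction depends on the freedom to choose warping functions subject only to an inequality.

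An Einstein metric solves an elliptic system and leaves no such freedom. Asymptotic cones of Ricci-flat manifolds can fail to be unique \cite{Hattori}, but we know of no earlier limit of Einstein manifolds of a fixed dimension whose Hausdorff and rectifiable dimensions differ. In this paper we construct one.

\subsection{Ricci-flat manifolds with Kasner ends}
For $p_1,p_2>0$, let $\G(p_1,p_2)$ be the metric completion of $(0,\infty)\times\R^2$ with the metric
\[ dr^2+r^{-2p_1}dy_1^2+r^{-2p_2}dy_2^2. \]
This \emph{Grushin half-space} is a smooth $3$-manifold away from the plane $\{r=0\}$, which has Hausdorff dimension $2+p_1+p_2$.

\begin{theorem}\label{main}
For every $n\geq12$ there is a complete Ricci-flat $n$-manifold whose asymptotic cone is unique, has rectifiable dimension $3$, and has Hausdorff dimension strictly between $3$ and $4$.
\end{theorem}

The construction determines the cone up to a small error in the exponents.

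\begin{theorem}\label{submain}
Fix integers $m,b\geq2$ and $\alpha\in(0,1)$, and put
\[ A=\alpha^2+\frac{(1-\alpha)^2}{b},\qquad \bar p_1=\frac{1-A}{1+A},\qquad \bar p_2=\frac{2\alpha}{1+A}\cdot\frac{m-1}{m+1}. \]
For every $\eta>0$ there is a complete Ricci-flat manifold of dimension $m+b+3$ whose asymptotic cone is $\G(p_1,p_2)$ with $|p_i-\bar p_i|<\eta$.
\end{theorem}

For $m=5$, $b=4$ and $\alpha=1/2$, the manifold has dimension $12$ and $2+\bar p_1+\bar p_2=191/63>3$. Letting $m$ and $b$ grow, we obtain a set of Hausdorff dimensions that is dense in $(3,2+\sqrt2)$. We do not settle the question in dimensions below $12$.

Our building blocks are the periodic Weyl metrics of Myers \cite{Myers} and Korotkin--Nicolai \cite{KN}, in the higher-dimensional form studied in \cite{ER,KRWY}. They are determined by potentials of rods, along each of which one circle fiber closes up (Section \ref{reduction}). At infinity they approach Kasner metrics with exactly one shrinking circle. Unwrapping this circle gives a Grushin half-plane, but the boundary has dimension less than $2$. To exceed the rectifiable dimension we need two shrinking circles that share one radial direction. We therefore replace a circle of one Weyl metric by the whole torus at infinity of another. The result is Ricci-flat but singular along an axis, and we resolve it by a small copy of the second metric (Section \ref{approx}). We study the linearized operator on the two models in Section \ref{models} and prove uniform weighted estimates in Section \ref{estimates}. In Section \ref{perturbation} we correct the glued metric to a Ricci-flat one, letting the exponents at infinity vary.

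The gluing is carried out in Bianchi gauge, as in \cite{Biquard,Anderson}. The main difficulty is that the inserted metric is extended along a submanifold. A negative mode of the Lichnerowicz operator would then resonate with high frequencies on that submanifold, as in the instability of black strings \cite{GL}. We exclude such modes by imposing a dihedral symmetry, using an argument modeled on Brill's proof of positive mass \cite{Brill,GH}.

\section{Weyl Reduction}\label{reduction}

\subsection{Warped products}
On symmetric $2$-tensors we write $L=\nabla^*\nabla-2\mathring R$ and $Q(h)=\int|\nabla h|^2-2\langle\mathring Rh,h\rangle$. We put $\beta h=-\dv h+\frac12d\tr h$, and we let $\dv^*\omega$ be the symmetric part of $\nabla\omega$. Recall from \cite{Besse} that
\begin{equation}\label{standard}
D\!\Ric(h)=\tfrac12\big(Lh+\Ric\circ h+h\circ\Ric\big)-\dv^*\beta h,\qquad 2\beta\dv^*\omega=\nabla^*\nabla\omega-\Ric(\omega).
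\end{equation}
On a Ricci-flat manifold, $\tr$ and $\dv$ intertwine $L$ with $\nabla^*\nabla$.

Consider $g=\gamma+\sum e^{2u_i}dx_i^2$, where $\gamma$ and $u_i$ live on a base $B$. Put $W=\sum u_i$, and let $e_i$ be the unit vector along $x_i$. Then
\begin{equation}\label{ricci}
\begin{gathered}
\Ric|_B=\Ric_\gamma-\sum(\nabla^2u_i+du_i^2),\qquad \Ric(e_i,e_i)=-\Delta u_i-\langle dW,du_i\rangle,\\
R_g=R_\gamma-2\Delta W-|dW|^2-\sum|du_i|^2 .
\end{gathered}
\end{equation}
Call a tensor \emph{diagonal} if it has the form $h=h_B+\sum h_ie^{2u_i}dx_i^2$ with $h_B$ and $h_i$ defined on $B$. For such a tensor,
\begin{equation}\label{divergence}
\dv h=\dv_\gamma h_B+h_B(\nabla W)-\sum h_i\,du_i,
\end{equation}
and the integrand of $Q$ is
\begin{equation}\label{density}
\begin{split}
|\nabla h_B|^2-2\langle\mathring R_\gamma h_B,h_B\rangle&+\sum|dh_i|^2+2\sum|h_B(\nabla u_i)|^2\\
&+4\Big\langle\sum h_i\nabla^2u_i,h_B\Big\rangle+2\Big|\sum h_i\,du_i\Big|^2 .
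\end{split}
\end{equation}

A \emph{Kasner end} is a metric on $[R,\infty)\times T^d$ that differs by $O(r^{-\infty})$ from
\begin{equation}\label{kasner}
dr^2+\sum r^{2p_i}dy_i^2,\qquad \sum p_i^2=1 .
\end{equation}
Here and below, a bound $O(r^s)$ includes the bounds $O(r^{s-k})$ on $k$-th derivatives, and $O(r^{-\infty})$ means $O(r^s)$ for all $s$. If $P=\sum p_i$, the metric \eqref{kasner} satisfies
\begin{equation}\label{soliton}
\Ric+\nabla^2\big((P-1)\log r\big)=0 .
\end{equation}
It is Ricci-flat when $P=1$.

\subsection{Periodic Weyl metrics}
We recall the construction of \cite{Myers,KN,ER,KRWY}. Divide $\R/\Z$ into $m\geq2$ consecutive arcs $I_j$ of lengths $\alpha_j$. Regard $(\rho,\zeta)$ as cylindrical coordinates on $\R^2\times\R/\Z$, and let
\[ u_j=\alpha_j\log\rho-\sum_{k\neq0}\widehat{1_{I_j}}(k)K_0(2\pi|k|\rho)e^{2\pi ik\zeta} \]
be the potential of a uniform rod on $I_j$. It is harmonic off $I_j$, and $\sum u_j=\log\rho$. The metric
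\[ g=e^{2\nu}(d\rho^2+d\zeta^2)+\sum e^{2u_j}d\theta_j^2 \]
is Ricci-flat when
\begin{equation}\label{nu}
\nu_\rho=\frac\rho2\sum(u_{j,\rho}^2-u_{j,\zeta}^2)-\frac1{2\rho},\qquad \nu_\zeta=\rho\sum u_{j,\rho}u_{j,\zeta}.
\end{equation}
These equations are integrable. The period of $d\nu$ around the $\zeta$-circle vanishes, as one sees by letting $\rho\to\infty$.

Near the interior of $I_j$, the functions $u_j-\log\rho$ and $\nu$ are smooth in $(\rho^2,\zeta)$, and by Equation \ref{nu} their difference is constant on $I_j$. So for one choice of the period of $\theta_j$, that circle closes up smoothly on $I_j$. At a common endpoint $c$ of $I_j$ and $I_{j+1}$, write $\rho=s_1s_2$ and $\zeta-c=\frac12(s_2^2-s_1^2)$. Then $u_j-\log s_1$, $u_{j+1}-\log s_2$ and the other $u_i$ are smooth in $(s_1^2,s_2^2)$. So is $\nu+\frac12\log(s_1^2+s_2^2)$, which is bounded by Equation \ref{nu} and has smooth Laplacian in $(s_1,s_2)$ by Equation \ref{ricci}. Thus $g$ extends to a complete Ricci-flat manifold $N(\alpha_1,\dots,\alpha_m)$ of dimension $m+2$, on which $O(2)^m$ acts isometrically.

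Put $|\alpha|^2=\sum\alpha_j^2$. This manifold has a Kasner end, with $r$ a constant multiple of $\rho^{(1+|\alpha|^2)/2}$. The exponents of $\theta_j$ and $\zeta$ are
\begin{equation}\label{exponents}
\frac{2\alpha_j}{1+|\alpha|^2}\qquad\text{and}\qquad-\frac{1-|\alpha|^2}{1+|\alpha|^2}.
\end{equation}

\subsection{Splitting a circle}
The following operation is familiar from the theory of Weyl metrics \cite{ER}. Let $g'$ be a Ricci-flat warped product as above, and let $e^{2u}d\theta^2$ be one of its circles. Given $a=(a_i)$ with $\sum a_i=\sum a_i^2=1$, let $g$ be the metric obtained by replacing $e^{2u}d\theta^2$ with $\sum e^{2a_iu}dx_i^2$. A diagonal tensor $h$ for $g$ determines a pair $(h',\tau)$. The diagonal tensor $h'$ for $g'$ has $\theta$-component $\sum a_ih_i$ and otherwise has the same components as $h$. The function $\tau$ is the projection of $(h_i)$ to $a^\perp$.

\begin{lemma}\label{split}
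The metric $g$ is Ricci-flat. Moreover $|h|^2=|h'|^2+|\tau|^2$ and $\dv_gh=\dv_{g'}h'$, and $L_gh$ corresponds to $(L_{g'}h',-\Delta_{g'}\tau)$.
\end{lemma}
\begin{proof}
The operation does not change $W$, $\sum du_i^2$ or the volume density $e^W$. The claims now follow from Equations \ref{ricci}, \ref{divergence} and \ref{density}.
\end{proof}

\section{The Linearized Equation on the Model Spaces}\label{models}

\subsection{Kasner ends}
Consider a Kasner end with $|P-1|\leq1/10$, and set $t=\log r$. Write a tensor in the orthonormal frame of \eqref{kasner} as $h=\bar h+h^\perp$, where $\bar h$ is its average over the torus. We consider only tensors for which $\bar h$ is diagonal and $h$ is independent of those $y_i$ with $p_i\geq0$. In our applications this is forced by symmetry. Constants will depend on an upper bound for the periods of the remaining $y_i$, but not on a lower bound.

For the exact metric \eqref{kasner}, $L$ preserves the splitting. If $\bar h$ has components $(h_0,h_i)$, with $h_0$ radial, then \eqref{density} equals $|\partial_r\bar h|^2+2r^{-2}(h_0-\sum p_ih_i)^2$. Therefore
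\begin{equation}\label{ode}
r^2L\bar h=\big(-\partial_t^2-(P-1)\partial_t+4\Pi\big)\bar h,
\end{equation}
where $\Pi$ is the orthogonal projection onto the vector $(1,-p_1,\dots,-p_d)$. The circles on which $h^\perp$ depends have bounded length, and the curvature and connection coefficients tend to zero. So for $h^\perp$ supported far out,
\begin{equation}\label{massive}
Q(h^\perp)\geq c\int|\nabla h^\perp|^2+|h^\perp|^2 .
\end{equation}

\begin{lemma}\label{end}
\begin{enumerate}
\item Let $\sigma=\pm\frac12$. If $h$ is compactly supported in $\{r\geq R_1\}$ with $R_1$ large, then $\|r^{-1-\sigma}h\|_{L^2}\leq C\|r^{1-\sigma}Lh\|_{L^2}$.
\item Suppose that $P=1$, $Lh=0$ and $r^{-3/2}h\in L^2$. Then $h=k_0+k_1\log r+O(r^{-1})$ for constant diagonal tensors $k_0,k_1\in\ker\Pi$.
\end{en2umerate}
\end{lemma}
\begin{proof}
(1) First take the exact metric. The indicial roots of Equation \ref{ode} are close to $0,0,2,-2$, and the weight corresponds to the rate $\sigma-(P-1)/2$, which stays away from them. The estimate for $\bar h$ follows by Fourier transform in $t$. For $h^\perp$, apply Equation \ref{massive} to $r^sh^\perp$. This gives $\|r^sh^\perp\|\leq C\|r^sLh^\perp\|$ for any fixed $s$, if $R_1$ is large. The $O(r^{-\infty})$ perturbation is absorbed by interior elliptic estimates.

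(2) By interior estimates $h$ grows polynomially, so the exact operator sends $\bar h$ and $h^\perp$ to $O(r^{-\infty})$. The preceding estimate, applied with bounded truncations of the weights $r^s$, gives $h^\perp=O(r^{-\infty})$. Now integrate Equation \ref{ode}. The hypothesis excludes the solution $r^2$.
\end{proof}

\subsection{Nondegeneracy}
\begin{proposition}\label{nondeg}
Let $h$ be an $O(2)^m$-invariant tensor on $N(\alpha_1,\dots,\alpha_m)$ with $Lh=0$ and $h=O(r^{-1})$. Then $h=0$.
\end{proposition}
\begin{proof}
The functions $|\tr h|$ and $|\dv h|$ are subharmonic and decay, so they vanish. Hence $D\!\Ric(h)=0$. By invariance $h$ is diagonal. Write $h_j=2v_j$ and $w=\sum v_j$.

By Equation \ref{ricci}, $e^W$ is harmonic on the base of a Ricci-flat warped product. Consequently the variation $\mu$ of $*de^W=d\zeta$ in the direction $h$ is a closed form. Its Euclidean norm in the coordinates $(\rho,\zeta)$ is bounded by a multiple of $|h|+\rho e^\nu|dw|_g$. This is locally bounded up to the axis, and is $O(r^{-1})$ at infinity. So $\mu$ has zero period, and $\mu=dz$ for a Lipschitz function $z$. Set
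\[ X=\rho w\,\partial_\rho+z\,\partial_\zeta,\qquad k=h-\mathcal L_Xg\qquad\text{on }\{\rho>0\}. \]
The field $X$ is the variation of the isothermal coordinates $(\rho,\zeta)$. Therefore $k_B=2\sigma\gamma$ for a function $\sigma$, and the functions $\tilde v_j=k_j/2=v_j-Xu_j$ have sum zero. Linearizing Equation \ref{ricci} shows that each $\tilde v_j$ is harmonic on $\R^2\times\R/\Z$ off the axis.

The function $\rho\,\partial_\rho u_j$ is bounded. The function $\partial_\zeta u_j$ is bounded except for poles $\pm1/(2\,\mathrm{dist})$, of opposite signs, at the two endpoints of $I_j$. Thus $\tilde v_j$ is harmonic except for two point charges, whose sum is proportional to the difference of the values of $z$ at these endpoints. Since $\tilde v_j\to0$ at infinity, the total charge is zero. So $z$ has the same value at all endpoints, and we may take this value to be $0$. Now $\tilde v_j$ is bounded and harmonic, and hence zero. The linearization of Equation \ref{nu} gives $d\sigma=0$, and $\sigma\to0$ at infinity. We conclude that $h=\mathcal L_Xg$ on $\{\rho>0\}$.

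By Equation \ref{standard}, $\nabla^*\nabla X=0$ there. The field $X$ is bounded near the endpoints, because $z$ vanishes at them and $e^\nu=O(\mathrm{dist}^{-1/2})$. It is bounded at infinity, because $|\rho w|+|z|\leq C\rho/r$ and $e^\nu\leq Cr/\rho$. The set $\{\rho=0\}$ has codimension two and the volume growth is quadratic. So there are cutoffs $\chi$, compactly supported in $\{\rho>0\}$ and tending to $1$, with $\int|d\chi|^2\to0$. Since $\int|\nabla(\chi X)|^2=\int|d\chi|^2|X|^2$, we get $\nabla X=0$.
\end{proof}

\subsection{Stability under dihedral symmetry}
From now on $N=N(1/m,\dots,1/m)$. The dihedral symmetries of the rods act on $N$ isometrically, permuting the circles. Let $G_N$ be the group that they generate together with $O(2)^m$.

\begin{proposition}\label{stable}
We have $Q(h)\geq0$ for all compactly supported $G_N$-invariant $h$ on $N$.
\end{proposition}
\begin{proof}
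Suppose not. The curvature tends to zero, so there is an invariant $L^2$ eigentensor $h$ with negative eigenvalue. It decays exponentially in $r$. Its trace and divergence vanish, because $\nabla^*\nabla$ has no negative eigenvalue.

We first put $h$ in conformal gauge. The fixed set $\Sigma$ of the reflections $\theta_j\mapsto-\theta_j$ is a smooth surface, made of $2^m$ copies of the base glued along the rods. Conformally it is a closed Riemann surface with finitely many punctures. A finite subgroup $\Gamma\subset G_N$ acts on it, with quotient the half-strip over half a rod. This is a triangle with one ideal vertex. We seek a $\Gamma$-invariant vector field $X$ on $\Sigma$ such that $\mathcal L_X\gamma$ and $h|_\Sigma$ have the same trace-free part. This is a $\bar\partial$-equation.

On the ends it has an $O(\rho^{-\infty})$ solution by Fourier series, so we may assume that the data are compactly supported. By Serre duality, the obstructions to a solution vanishing at the punctures are the $\Gamma$-invariant quadratic differentials with at most simple poles there. Such a differential descends to the double of the triangle. That is a sphere, on which the differential has at most three simple poles, so it is zero. Thus $X$ exists, and on the ends it equals $c\,\partial_\rho+O(\rho^{-\infty})$. It extends to a smooth invariant field on $N$, and
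\[ k=h-\mathcal L_Xg=2\sigma\gamma+\sum2v_je^{2u_j}d\theta_j^2=O(\rho^{-1}). \]

Let $g_s$ be the smooth metric obtained by replacing $\nu$ with $\nu+s\sigma$ and $u_j$ with $u_j+sv_j$. By Equation \ref{ricci}, $e^{2s\sigma}R_{g_s}$ is a quadratic polynomial in $s$. Its constant term is zero. Its linear term is $DR(k)=DR(h)=0$. With $w=\sum v_j$, it follows that
\[ R_{g_s}=-s^2e^{-2s\sigma}\Big(|dw|^2+\sum|dv_j|^2\Big)\leq0 . \]
On the other hand, the second variation formula for the total scalar curvature gives
\[ \int\frac{d^2}{ds^2}\Big|_{s=0}\big(R_{g_s}\,dV_{g_s}\big)=-\frac12\int\langle k,Lh\rangle=-\frac12Q(h)>0 . \]
In the first equality, the linearized Einstein tensor of $k$ is $\frac12Lh$, and the boundary terms at infinity are $O(\rho^{-2})$. In the second we used $\dv Lh=0$. This is a contradiction.
\end{proof}

We need a quantitative form of Proposition \ref{stable}. Extend $r$ to a smooth positive $G_N$-invariant function on $N$.

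\begin{proposition}\label{hardy}
There is $C$ such that for all large $R$ and all $G_N$-invariant $h$ supported in $\{r\leq R\}$,
\[ \int\frac{|h|^2}{r^2(1+\log(R/r))^2}\leq CQ(h). \]
\end{proposition}
\begin{proof}
On the end, let $h^0(r)$ be the component of $\bar h$ in $\ker\Pi$. Fix a large $R_1$ and a cutoff $\chi$ which is $0$ for $r\leq R_1$ and $1$ for $r\geq2R_1$. Put $h^1=h-\chi h^0$ and
\[ \|h\|_{\mathcal E}^2=\int\big(|\nabla h^1|^2+r^{-2}|h^1|^2\big)+\int_{R_1}^\infty|\partial_rh^0|^2\,r\,dr+|h^0(R_1)|^2 . \]
Then $|h^0(r)|^2\leq C\log r\,\|h\|^2_{\mathcal E}$. Let $\mathcal E$ be the completion of the compactly supported invariant tensors in this norm. By Equations \ref{ode} and \ref{massive}, $Q$ is bounded on $\mathcal E$, and
\[ \|h\|_{\mathcal E}^2\leq CQ(h)+C\int_{r\leq R_2}|h|^2 \]
for some $R_2$. The last term is compact and $Q\geq0$. Hence the null space of $Q$ is finite-dimensional, and every $h$ can be written as $h=k+j$ with $k$ null and $\|j\|_{\mathcal E}^2\leq CQ(h)$.

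By Lemma \ref{end} and finiteness of the norm, $k=k_0+O(r^{-1})$. By Proposition \ref{nondeg}, $|k_0|$ is a norm on the null space. If $h$ is supported in $\{r\leq R\}$, then $k^0(R)=-j^0(R)$, so
\[ |k_0|^2\leq C\log R\cdot Q(h). \]
For $2R_1\leq r\leq R$ we have
\[ h=j^1+\big(j^0(r)-j^0(R)\big)+O(|k_0|r^{-1}). \]
The first term contributes at most $C\|j\|^2_{\mathcal E}$ to the integral in the statement. So does the second, by Hardy's inequality in the variable $\log(R/r)$. The third term and the region $\{r\leq2R_1\}$ together contribute at most $C(\log R)^{-2}(|k_0|^2+\|j\|_{\mathcal E}^2)\leq CQ(h)$.
\end{proof}

\section{Constructing an Approximate Solution}\label{approx}

\subsection{The singular space}
Fix $m,b,\alpha$ as in Theorem \ref{submain}. From now on we write $x$ for the coordinate $\zeta$ of $N$. By Equation \ref{exponents}, the end of $N$ has fiber $T^{m+1}$ and exponents
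\[ a=\Big(\frac2{m+1},\dots,\frac2{m+1},-\frac{m-1}{m+1}\Big), \]
the last of which belongs to $x$. Let
\[ N'=N\Big(\alpha,\frac{1-\alpha}b,\dots,\frac{1-\alpha}b\Big), \]
with circles $\theta_0',\dots,\theta_b'$ and periodic coordinate $\zeta$. The axis $H$ of $\theta_0'$ is a closed submanifold of codimension two. Let $r$ be the distance from $H$, and normalize $\theta_0'$ to have period $2\pi$. The metric is invariant under the group $O(2)$ that rotates $\theta_0'$, so near $H$ it has the form
\[ dr^2+r^2(1+O(r^2))\,d\theta_0'^2+g_H+O(r^2). \]

Let $(Y,g_Y)$ be obtained from $N'\setminus H$ by splitting the circle $\theta'_0$ with the exponents $a$. It is Ricci-flat and has dimension $m+b+3$. For small $r$,
\begin{equation}\label{nearH}
g_Y=dr^2+\sum r^{2a_i}dx_i^2+g_H+O(r^2),
\end{equation}
where the error is measured in the metric formed by the other terms. At infinity $Y$ has a Kasner end. Its exponents are $-\bar p_1$ for $\zeta$ and $-\bar p_2$ for $x$, and all the others lie in $(0,1)$.

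\subsection{Gluing}
Let $\eps>0$ be small. With $r$ rescaled by $\eps$, the end of $(N,\eps^2g_N)$ is
\[ dr^2+\sum r^{2a_i}dx_i^2+O\big((\eps/r)^\infty\big), \]
where $x_i$ has period $c_i\eps^{1-a_i}$ for fixed constants $c_i$. Give the coordinates $x_i$ on $Y$ the same periods. These all tend to zero with $\eps$. Form a manifold $M$ by replacing the region near $H$ in $Y$ with the corresponding region of $N\times H$.

Put $r_\eps=\eps^{9/10}$. Define $g_\eps$ to be $\eps^2g_N+g_H$ for $r\leq r_\eps$ and $g_Y$ for $r\geq2r_\eps$, and interpolate with a cutoff function of $r/r_\eps$. By Equation \ref{nearH}, for a fixed small $r_0$,
\begin{equation}\label{product}
g_\eps=\eps^2g_N+g_H+O(r^2)\qquad\text{on }\{r\leq r_0\}.
\end{equation}
Moreover, $\Ric(g_\eps)$ is supported in $\{r\leq2r_\eps\}$ and is $O(1)$, uniformly in $\eps$.

The group $G_N$ acts on the end of $N$ by affine maps of $T^{m+1}$, so it acts on $M$. So do the group $O(2)^b$ and the reflection of $\zeta$ about the midpoint of the first rod of $N'$, which permutes $\theta_1',\dots,\theta_b'$. Let $G$ be the group generated by all of these. All cutoffs and tensors below are $G$-invariant. In particular, torus averages on the end are diagonal, and Lemma \ref{end} applies. We divide the volume form by the coordinate volume of $T^{m+1}$, so that on $Y$ it induces an $\eps$-independent measure on the base.

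\subsection{Varying the end}
Write the model for the end of $Y$ as $e^{2t}dt^2+\sum e^{2q_it}dy_i^2$, where $t=\log r$. Let $\mathcal V$ be the space of $G$-invariant constant diagonal tensors $v=(v_0,v_i)$ in $\ker\Pi$, so that $v_0=\sum q_iv_i$. For small $\xi=(c,v)\in\mathcal V\times\mathcal V$, put $\kappa=(\sum(q_i+v_i)^2)^{1/2}$ and
\[ g^\xi=e^{2(\kappa t+c_0)}dt^2+\sum e^{2((q_i+v_i)t+c_i)}dy_i^2,\qquad f_\xi=\Big(\sum(q_i+v_i)-\kappa\Big)t . \]
In terms of the radius $e^{\kappa t+c_0}/\kappa$, this metric has the form \eqref{kasner} with exponents $(q_i+v_i)/\kappa$. By Equation \ref{soliton}, $\Ric(g^\xi)+\nabla^2f_\xi=0$.

Fix a cutoff $\chi$ supported in the end and equal to $1$ near infinity. Define $g_{\eps,\xi}$ by multiplying the lengths of $\partial_t$ and $\partial_{y_i}$ in $g_\eps$ by the factors $e^{\chi((\kappa-1)t+c_0)}$ and $e^{\chi(v_it+c_i)}$. These factors also identify the tensors for different $\xi$ isometrically. Then
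\begin{equation}\label{error}
\Ric(g_{\eps,\xi})+\dv^*(\chi\,df_\xi)=\Ric(g_\eps)+\Phi\xi+O(|\xi|^2r^{-\infty}).
\end{equation}
Here $\Phi$ is linear and independent of $\eps$, and $\Phi\xi=O(|\xi|r^{-\infty})$. The last two terms are supported in the end. By Equation \ref{standard},
\begin{equation}\label{phi}
\Phi\xi=\tfrac12L\dot g-\dv^*\omega,\qquad \dot g=2\chi(c+vt),\qquad \omega=\beta\dot g-\chi\Big(\sum v_i-v_0\Big)dt .
\end{equation}
Equation \ref{divergence} shows that $\omega=O(r^{-\infty})$.

\section{Weighted Estimates}\label{estimates}

\subsection{Spaces of tensors}
Let $r$ be a smooth invariant function on $M$ which is as above on $\{r\leq r_0\}$, is the Kasner radius of $g_{\eps,\xi}$ near infinity, and is comparable to $1$ in between. Then $r\geq c\eps$. After the torus fibers are unwrapped, $g_{\eps,\xi}$ has uniformly bounded geometry at scale $r$. Define
\[ w_\pm=\begin{cases}r(1+|\log r|)&r\leq1,\\ r^{1\pm1/2}&r\geq1,\end{cases}\qquad
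\|h\|_\pm=\big\|w_\pm^{-1}\big(|h|+r|\nabla h|+r^2|\nabla^2h|\big)\big\|_{L^2}. \]
Since the curvature is $O(r^{-2})$, integration by parts gives
\begin{equation}\label{H2}
\|h\|_\pm\leq C\|w_\pm^{-1}h\|_{L^2}+C\|w_\pm^{-1}r^2Lh\|_{L^2}.
\end{equation}
Note also that $r^2\leq w_+w_-$.

\begin{proposition}\label{apriori}
There are a region $K=\{r_1\leq r\leq R_1\}$ and a constant $C$ such that, for all small $\eps$ and $\xi$ and all $h$ with $\|h\|_\pm<\infty$,
\[ \|h\|_\pm\leq C\big(\|w_\mp Lh\|_{L^2}+\|h\|_{L^2(K)}\big). \]
\end{proposition}
\begin{proof}
First let $h$ be supported in $\{r\leq r_0\}$, where $w_+=w_-=w$. Let $L_0$ and $Q_0$ belong to the product metric $\eps^2g_N+g_H$. Write $h=h_N+h_*$, where $h_N$ is the component with both arguments tangent to $N$. Then
\[ Q_0(h)\geq\int_HQ_N(h_N)+\int|\nabla^Nh_*|^2-C\int|h|^2 . \]
The group $G_N$ acts trivially on $H$, so Proposition \ref{hardy} applies to $h_N$ on each slice. Applied to functions times $g_N$, it also gives the scalar Hardy inequality, which controls $h_*$ by Kato's inequality. For small $r_0$ we obtain $Q_0(h)\geq c\|w^{-1}h\|_{L^2}^2$. With Equation \ref{H2}, this yields $\|h\|_\pm\leq C\|wL_0h\|_{L^2}$. By Equation \ref{product},
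\[ \|w(L-L_0)h\|_{L^2}\leq C\sup_{r\leq r_0}w^2\cdot\|h\|_\pm, \]
which is absorbed for small $r_0$.

For $h$ supported far out in the end, the estimate follows from Lemma \ref{end} and Equation \ref{H2}. In general, use a fixed partition of unity and interior estimates. Compactly supported tensors are dense in both norms.
\end{proof}

\subsection{The limiting kernel}
Call a $G$-invariant tensor on $Y$ \emph{reduced} if it is also invariant under translations of $x$. The reflections in $G$ force a reduced tensor to be diagonal, so Lemma \ref{split} associates to it a pair $(h',\tau)$ on $N'\setminus H$. Let $\mathcal K$ be the space of reduced tensors $k$ with $Lk=0$ and $w_+^{-1}k\in L^2$.

\begin{lemma}\label{kernel}
If $h$ is reduced, and if $Lh=0$ and $w_+^{-1}h\in L^2$ near $H$, then $(h',\tau)$ extends smoothly across $H$. Every $k\in\mathcal K$ has an expansion $k=k_0+k_1\log r+O(r^{-1})$ with $k_0,k_1\in\mathcal V$, and $k=0$ if $k_0=k_1=0$. Moreover, for a constant $c_*>0$,
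\begin{equation}\label{pairing}
\int\langle k,\Phi(c,v)\rangle=c_*\big(\langle k_1,c\rangle-\langle k_0,v\rangle\big).
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{split}, $h'$ and $\tau$ solve elliptic equations whose coefficients are smooth across $H$. Take cutoffs that are functions of $\log r/\log s$ and pass from $0$ to $1$ on $\{s^2\leq r\leq s\}$. Their gradients are at most $C/w_+$. Letting $s\to0$ in the Caccioppoli inequality shows that $h'$ and $\tau$ are in $W^{1,2}$ near $H$. Since $H$ has zero capacity, they are weak solutions across $H$, and hence smooth.

The expansion is Lemma \ref{end}. If $k_0=k_1=0$, then $k'=0$ by Proposition \ref{nondeg}, and $\tau=0$ by the maximum principle.

Finally, $\dv k=\dv k'$ is a harmonic $1$-form on $N'$ that tends to zero, so it vanishes. The term $\dv^*\omega$ in Equation \ref{phi} therefore pairs to zero with $k$. Green's formula for the term $L\dot g$ gives Equation \ref{pairing}.
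\end{proof}

By Lemma \ref{kernel}, $\mathcal K$ is finite-dimensional and the pairing \eqref{pairing} maps $\mathcal V\times\mathcal V$ onto $\mathcal K^*$. Fix a subspace $\Xi\subset\mathcal V\times\mathcal V$ that is mapped isomorphically onto $\mathcal K^*$.

\subsection{Inverting the linearized operator}
\begin{proposition}\label{inverse}
For all small $\eps$ and $\xi$, and every $f$ with $w_+f\in L^2$, the equation $\frac12Lh+\Phi\lambda=f$ on $(M,g_{\eps,\xi})$ has a unique solution with $\|h\|_-<\infty$ and $\lambda\in\Xi$. It satisfies
\[ \|h\|_-+|\lambda|\leq C\|w_+f\|_{L^2}, \]
with $C$ independent of $\eps$ and $\xi$.
\end{proposition}
\begin{proof}
Suppose that the estimate fails along a sequence $\eps_i,\xi_i\to0$. Normalize so that $\|h_i\|_-+|\lambda_i|=1$ and $\|w_+f_i\|_{L^2}\to0$. Lift the $h_i$ to the cover of $Y$ in which $T^{m+1}$ is unwrapped. A subsequence converges weakly in $W^{2,2}_{loc}$ and strongly in $L^2_{loc}$. The limit $h$ is reduced, because the periods tend to zero. We may assume that $\lambda_i\to\lambda$. By Proposition \ref{apriori}, $(h,\lambda)\neq0$.

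The limit satisfies $\frac12Lh+\Phi\lambda=0$ and $\|h\|_-<\infty$. By Lemma \ref{kernel}, the associated pair is smooth on $N'$. We may thus integrate by parts against any $k\in\mathcal K$. There is no contribution from infinity, since $k$ grows at most logarithmically. This gives $\int\langle k,\Phi\lambda\rangle=0$ for all $k\in\mathcal K$, so $\lambda=0$. Then $h\in\mathcal K$, and $\|h\|_-<\infty$ forces both of its leading coefficients to vanish. So $h=0$, a contradiction.

The operator is therefore injective with closed range. If it is not surjective along some sequence, there are nonzero invariant tensors $k_i$ with
\[ w_+^{-1}k_i\in L^2,\qquad Lk_i=0,\qquad \int\langle k_i,\Phi\lambda\rangle=0\quad\text{for all }\lambda\in\Xi . \]
Normalize $\|k_i\|_+=1$. As before, Proposition \ref{apriori} produces a nonzero limit $k\in\mathcal K$. Since $\Phi\lambda$ decays rapidly, $k$ annihilates $\Phi\Xi$. This contradicts the choice of $\Xi$.
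\end{proof}

For the nonlinear problem we also need pointwise control. Let $\|\cdot\|_{C^{j,1/2}}$ be the supremum over $M$ of $\max(1,r)^{1/4}$ times the scale-invariant H\"older norm on balls of radius $cr$ in the local covers. Put $\vartheta=\eps/|\log\eps|$ and
\[ \|h\|_{S_1}=\|h\|_-+\vartheta\|h\|_{C^{2,1/2}},\qquad \|f\|_{S_2}=\|w_+f\|_{L^2}+\vartheta\|r^2f\|_{C^{0,1/2}} . \]

\begin{proposition}\label{schauder}
The solution in Proposition \ref{inverse} satisfies $\|h\|_{S_1}+|\lambda|\leq C\|f\|_{S_2}$.
\end{proposition}
\begin{proof}
By the Schauder estimates, it suffices to bound the mean of $|h|^2$ on each ball of radius $cr$. Since $|h|$ is $G$-invariant, this is at most a constant times its mean on the union of the $G$-translates of the doubled ball.

For $r\leq1$, this union has normalized volume at least $cr^4$. One factor $r^2$ comes from $N$. The other comes from $H$, in which the torus orbits have codimension at most two. So the root mean square of $h$ is at most $Cw_-r^{-2}\|h\|_-\leq C\vartheta^{-1}\|h\|_-$. For $r\geq1$ the union has volume at least $cr^{1+P}$, and the root mean square is at most $Cr^{-P/2}\|h\|_-\leq Cr^{-1/4}\|h\|_-$.
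\end{proof}

\section{Perturbation to an Exact Solution}\label{perturbation}

\subsection{Error estimates}
For $\xi\in\Xi$ with $|\xi|\leq\eps^{7/4}$, write $g=g_{\eps,\xi}+h$ and define
\[ \mathcal F_\xi(h)=\Ric(g)+\dv_g^*\big(\beta h+\chi\,df_\xi\big), \]
where $\beta$ is taken with respect to $g_{\eps,\xi}$. We decompose
\[ \mathcal F_\xi(h)=\Phi\xi+E_\xi+\tfrac12Lh+\mathcal N_\xi(h),\qquad E_\xi=\mathcal F_\xi(0)-\Phi\xi . \]

\begin{proposition}\label{errors}
We have $\|E_\xi\|_{S_2}\leq C\eps^{9/5}|\log\eps|$. If $h_1$ and $h_2$ have $S_1$-norm at most $\eps^{7/4}$, then
\[ \|\mathcal N_\xi(h_1)-\mathcal N_\xi(h_2)\|_{S_2}\leq C\eps^{3/4}|\log\eps|^3\,\|h_1-h_2\|_{S_1}. \]
\end{proposition}
\begin{proof}
The tensor $\Ric(g_\eps)$ is $O(1)$ and supported in $\{r\leq2r_\eps\}$. This region has normalized volume at most $Cr_\eps^2$, and on it $w_+\leq Cr_\eps|\log\eps|$. So $\|\Ric(g_\eps)\|_{S_2}\leq Cr_\eps^2|\log\eps|$. The first claim follows from Equation \ref{error}.

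By Equation \ref{standard}, the linear part of $\mathcal N_\xi$ consists of terms containing $\Ric(g_{\eps,\xi})$ or $\chi\,df_\xi$. In scale-invariant norms, their coefficients have size at most $C(r_\eps^2+|\xi|)\leq C\eps^{7/4}$. The remaining terms are at least quadratic in $h$, and $\|h_i\|_{C^{2,1/2}}\leq\eps^{3/4}|\log\eps|$. Hence, for $h=h_1-h_2$,
\[ r^2|\mathcal N_\xi(h_1)-\mathcal N_\xi(h_2)|\leq C\eps^{3/4}|\log\eps|\,\big(|h|+r|\nabla h|+r^2|\nabla^2h|\big), \]
and the analogous H\"older estimate holds. Since $w_+w_-\leq Cr^2|\log\eps|^2$ on $M$, the second claim follows.
\end{proof}

\subsection{The Ricci-flat metric}
\begin{proposition}\label{exact}
For all small $\eps$ there are $\xi\in\Xi$ with $|\xi|\leq\eps^{7/4}$ and a complete Ricci-flat metric $g$ on $M$ with $|g-g_{\eps,\xi}|\leq Cr^{-1/4}$ at infinity.
\end{proposition}
\begin{proof}
Fix $\xi$. By Propositions \ref{schauder} and \ref{errors} and the contraction mapping principle, the equation
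\[ \tfrac12Lh+\Phi\lambda=-E_\xi-\mathcal N_\xi(h) \]
has a unique solution with $\|h\|_{S_1}+|\lambda|\leq\eps^{7/4}$. It satisfies $\mathcal F_\xi(h)=\Phi(\xi-\lambda)$.

The map $\xi\mapsto\lambda$ is continuous. Indeed, if $\xi_i\to\xi$, then the solutions subconverge locally to a solution for $\xi$ with the same bound, and that solution is unique. By Brouwer's theorem there is $\xi$ with $\lambda=\xi$. For this $\xi$,
\[ \Ric(g)+\dv_g^*\omega=0,\qquad \omega=\beta h+\chi\,df_\xi . \]
The system is elliptic, so $g$ is smooth. It is complete because $h$ is uniformly small.

To see that $\omega=0$ we use the maximum principle, as in \cite{FLW}. The Bianchi identity and Equation \ref{standard} give $\nabla^*\nabla\omega=\Ric(\omega)$. Therefore
\[ \tfrac12\Delta|\omega|^2=|\nabla\omega|^2-\Ric(\omega,\omega)=|\nabla\omega|^2+\tfrac12\langle\omega,d|\omega|^2\rangle . \]
Since $|\omega|\to0$ at infinity, $\omega$ vanishes. So $\Ric(g)=0$.
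\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{submain}}

\begin{proof}[Proof of Theorem \ref{submain}]
Let $g$ be given by Proposition \ref{exact}. At infinity it is asymptotic to a metric of the form \eqref{kasner}, with exponents within $C\eps^{7/4}$ of those of $Y$. For small $\eps$, the exponents of $\zeta$ and $x$ are $-p_1$ and $-p_2$ with $|p_i-\bar p_i|<\eta$, and all the others lie in $(0,q]$ for some $q<1$.

The circle-valued coordinate $x$ is smooth on $N\times H$ and on $Y$, and so on $M$. The coordinate $\zeta$ is smooth on $N'$. Near $H$ it is homotopic to the pullback of $\zeta|_H$, so after a modification there it is also defined on $M$. We obtain a smooth map $M\to T^2$ which on the end is the coordinate projection. Let $\widetilde M$ be the induced connected $\Z^2$-cover. Let $(y_1,y_2):\widetilde M\to\R^2$ be the lifted map, scaled to agree with the Kasner coordinates. We claim that the asymptotic cone of $\widetilde M$ is $\G=\G(p_1,p_2)$.

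Fix $\eta'>0$. For large $R$, consider
\[ \phi=(\max(r,R),y_1,y_2):\widetilde M\to\G . \]
This map is $(1+\eta')$-Lipschitz. On $\{r\geq R\}$ this follows from the asymptotics of $g$. On $\{r\leq R\}$ it holds because $dy_i$ is bounded on the preimage of any compact subset of $M$, and because the coefficients $r^{-2p_i}$ are decreasing and tend to zero.

For the reverse inequality, observe that replacing $r$ by $\max(r,R)$ does not lengthen curves in $\G$. So two points of $\{r\geq R\}\subset\G$ are joined by almost minimizing curves in that region. Such a curve lifts to $\widetilde M$ with its length multiplied by at most $1+\eta'$. The fiber of $\phi$ at radius $r>R$ has diameter at most $Cr^q$. Every point of $\widetilde M$ or of $\G$ with $r\leq R$ lies within a bounded distance of $\{r=R\}$.

On a ball of radius $D$ about a fixed point, $\phi$ therefore distorts distances by at most $C\eta'D+CD^q+C(R)$, and its image is $C(R)$-dense. The space $\G$ has the dilations
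\[ (r,y_1,y_2)\mapsto(sr,s^{1+p_1}y_1,s^{1+p_2}y_2), \]
which multiply distances by $s$. Letting $D\to\infty$ and then $\eta'\to0$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $m=5$, $b=4$ and $\alpha=1/2$. Then $A=5/16$, and
\[ \bar p_1=\frac{11}{21},\qquad \bar p_2=\frac{32}{63},\qquad \bar p_1+\bar p_2=\frac{65}{63}. \]
Theorem \ref{submain} gives a complete Ricci-flat $12$-manifold with asymptotic cone $\G=\G(p_1,p_2)$, where $1<p_1+p_2<2$. Its product with a flat torus $T^{n-12}$ has the same cone.

The open set $\{r>0\}\subset\G$ is a smooth Riemannian $3$-manifold. It has positive limit measure, so the rectifiable dimension is $3$.

A curve of length $D$ starting on $\{r=0\}$ stays in $\{r\leq D\}$, and so changes $y_i$ by at most $D^{1+p_i}$. Conversely, such a displacement is achieved with length $O(D)$ by moving out to $r=D$ and back. The distance on $\{r=0\}$ is thus comparable to $\sum|y_i-y_i'|^{1/(1+p_i)}$. Balls of radius $D$ in this plane have Lebesgue measure comparable to $D^{2+p_1+p_2}$. Hence the plane, and with it $\G$, has Hausdorff dimension $2+p_1+p_2\in(3,4)$.
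\end{proof}

\begin{remark}
The bounds in our results are optimal for ends of this type. Suppose that a Ricci-flat Kasner end in dimension $n$ has exactly two negative exponents, with sum $-s$. The relations $\sum p_i=\sum p_i^2=1$ give
\[ \frac{(1+s)^2}{n-3}+\frac{s^2}2\leq1 . \]
So $s<\sqrt2$, and $s>1$ forces $n\geq12$. As $m,b\to\infty$, the sum $\bar p_1+\bar p_2$ tends to $(1+2\alpha-\alpha^2)/(1+\alpha^2)$, which takes every value in $(1,\sqrt2]$.
\end{remark}

\end{document}
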